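\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sq}{\subseteq}
\newcommand{\ul}{\underline}
\newcommand{\Dz}{\cD^{(0)}}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
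\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Closed support and finite length for local cohomology \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-30pt}

\begin{abstract}
We prove that the modules $H^i_I(R)$ have closed support for every Noetherian ring $R$ of prime characteristic whose local rings are complete intersections, in any codimension. The same holds if $R$ is the quotient, by a regular sequence, of a ring with complete local finite $F$-representation type. Over a ring with complete local finite $F$-representation type we also show that finitely generated unit modules, and hence local cohomology modules, have finite length, both as unit modules and as $\cD$-modules. An example shows that ``complete intersection'' cannot be weakened to ``Gorenstein''.
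\end{abstract}

\section{Introduction}

Fix a commutative Noetherian ring $R$, an ideal $I \sq R$ and an integer $i$. The module $H^i_I(R)$ is rarely finitely generated, and one looks for weaker forms of finiteness. This paper concerns two of them.
\begin{enumerate}[(1)]
\item Is the support of $H^i_I(R)$ closed? Equivalently, does it have finitely many minimal elements?
\item Does $H^i_I(R)$ have finite length once differential operators, or Frobenius, are allowed to act?
\end{enumerate}

Question (1) is attributed to Huneke and Lyubeznik; see \cite{HKM09}. The answer is yes if there are finitely many associated primes. In characteristic $p>0$ this covers regular rings \cite{HS93} and rings with finite $F$-representation type (FFRT) \cite{TT08} \cite{HNB17} \cite{DQ20}. Hypersurfaces can have infinitely many associated primes \cite{Kat02}, but Hochster--N\'u\~nez-Betancourt and Katzman--Zhang proved that in characteristic $p$ the support is still closed \cite{HNB17} \cite{KZ18}. Bhatt and Ma recently showed that (1) fails in general, even for normal domains \cite{BM26}. The case of complete intersections, raised in \cite[Question 2]{Hoc19} and studied in \cite{Lew22} \cite{CL20}, has remained open. The strongest result we know of is that of Gintz and Zhang, who treat $S/(f_1,f_2)$ for $S$ regular of characteristic $p$ and $f_1,f_2$ a regular sequence \cite{GZ25}.

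For regular rings of characteristic $p$, under mild hypotheses, (2) was answered by Lyubeznik's theory of $F$-modules \cite{Lyu97}; see also \cite{Hoc07} \cite{BB11}. Finite length over differential operators is also known for some singular rings, such as direct summands of polynomial rings \cite{AHN17} and graded strongly $F$-regular rings with FFRT \cite{AHJ21}.

Quinlan-Gallego \cite{QG23} extended the theory of $F$-modules to rings with \emph{complete local finite $F$-representation type} (CL-FFRT), that is, $F$-finite rings whose completed local rings all have FFRT. For such a ring $R$ he proved:
\begin{enumerate}[(a)]
\item Finitely generated unit modules form an abelian category with the ascending chain condition.
\item Iterated local cohomology modules of $R$ belong to this category, and have finitely many associated primes.
\item If $g$ is a nonzerodivisor then $H^i_I(R/gR)$ has closed support.
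\end{enumerate}
He left open whether the descending chain condition holds in (a). We prove that it does, and we extend (c) to all codimensions.

Section \ref{scn-background} collects background. In Section \ref{scn-ci} we settle (1) for complete intersections of characteristic $p$. The ring need not be $F$-finite, excellent, or a quotient of a regular ring.

\begin{theorem*}[Thm. \ref{thm-ci}, Cor. \ref{cor-ci}]
Let $R$ be a Noetherian ring of characteristic $p>0$. If $R_\fp$ is a complete intersection and $H^i_I(R)_\fp=0$, then $H^i_I(R)$ vanishes on a neighborhood of $\fp$. Consequently $H^i_I(R)$ has closed support whenever all, or all but finitely many, of the local rings of $R$ are complete intersections.
\end{theorem*}

The main point is a rigidity property of Koszul cohomology (Lemma \ref{lemma-rigid}). It converts vanishing in one degree into vanishing in all large degrees for a truncated complex, and Frobenius can spread out a condition of the second kind. In Section \ref{scn-koszul} we apply the same property to unit modules.

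\begin{theorem*}[Thm. \ref{thm-koszul}, Cor. \ref{cor-quotient}]
Let $R$ have {\upshape CL-FFRT} and let $f_1,\dots,f_c \in R$. The Koszul cohomology modules on $f_1,\dots,f_c$ of a bounded complex of finitely generated unit modules have closed support. In particular, if the sequence is regular then $H^i_I(R/(f_1,\dots,f_c))$ has closed support.
\end{theorem*}

The proof also applies to $F$-finite $F$-modules over any regular ring of characteristic $p$, which answers \cite[Question 4.2]{GZ25}. Section \ref{scn-length} deals with (2).

\begin{theorem*}[Thm. \ref{thm-finite-sub}, Thm. \ref{thm-D-length}]
Let $R$ have {\upshape CL-FFRT}. A finitely generated unit module has only finitely many unit submodules, and it has finite length over the ring $\cD$ of differential operators of $R$. In particular $R$, $R[1/f]$ and $H^{i_1}_{I_1}\circ\cdots\circ H^{i_s}_{I_s}(R)$ are $\cD$-modules of finite length.
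\end{theorem*}

Finally, in Section \ref{scn-example} we modify the construction of Bhatt and Ma to show that the first theorem does not extend to Gorenstein rings.

\begin{theorem*}[Thm. \ref{thm-example}]
Over every algebraically closed field there are a finitely generated Gorenstein domain and an ideal for which the second local cohomology module of the ring does not have closed support.
\end{theorem*}

\begin{remark}
One would like to answer (1) for complete intersections of every characteristic. We have not been able to do so, and as far as we know the question is open even for hypersurfaces over $\mathbb C$. Lemma \ref{lemma-rigid} and Proposition \ref{prop-gap} hold in all characteristics. What is missing is a substitute for Frobenius in the last step of the proof of Theorem \ref{thm-ci}.
\end{remark}

\section{Background} \label{scn-background}

\subsection{Koszul and \v Cech complexes}

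Complexes are indexed cohomologically, and $\tau^{\le i}$, $\tau^{>i}$ denote the canonical truncations. Given $\ul f=f_1,\dots,f_c$ in $R$, let $K(\ul f)$ be the tensor product of the complexes $R\xrightarrow{f_j}R$, each placed in degrees $0$ and $1$. For a complex $X$ put $H^j(\ul f;X)=H^j(K(\ul f)\otimes_R X)$. With $\ul f'=f_1,\dots,f_{c-1}$ there are natural exact sequences
\begin{equation} \label{eq-les}
H^{j-1}(\ul f';X)\longrightarrow H^j(\ul f;X)\longrightarrow H^j(\ul f';X)\xrightarrow{\ \pm f_c\ } H^j(\ul f';X).
\end{equation}
We use three more standard facts.
\begin{enumerate}[(K1)]
\item If $H^j(\ul f;X)=0$ then $H^j(f_1^n,\dots,f_c^n;X)=0$ for all $n \ge 1$. This follows from the exact triangles $K(u)\to K(uv)\to K(v)$.
\item If $g_1,\dots,g_c\in(\ul f)$ then $K(\ul f)\otimes K(\ul g)\cong K(\ul f)\otimes K(0,\dots,0)$, and so $K(\ul f)[-c]$ is a direct summand of this complex.
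\item If $\ul f$ is regular on a module $M$ then $K(\ul f)\otimes M$ is quasi-isomorphic to $(M/\ul fM)[-c]$.
\end{enumerate}

For generators $\ul x=x_1,\dots,x_s$ of $I$ we write $\check C(\ul x)$ for the \v Cech complex. It is a bounded complex of flat modules, and $H^i_I(M)=H^i(\check C(\ul x)\otimes M)$. In characteristic $p$ we write $F^t_*$ for restriction of scalars along the $t$-th iterate of Frobenius. Setting $K_e=K(x_1^{p^e},\dots,x_s^{p^e})$, we have
\begin{equation} \label{eq-frob}
\check C(\ul x)=\varinjlim_e K_e, \qquad K_e\otimes_R F^t_*R\cong F^t_*K_{e+t},
\end{equation}
and the isomorphisms are compatible with the transition maps.

\subsection{Modules of finite projective dimension}

A Noetherian local ring is a \emph{complete intersection} if its completion is the quotient of a regular local ring by a regular sequence. Such rings are Gorenstein, and their localizations are complete intersections \cite{Avr75}.

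\begin{theorem}[{\cite[Thm. I.1.7]{PS73}}] \label{thm-PS}
If $R$ is Noetherian of characteristic $p>0$ and $Y$ is a finitely generated module of finite projective dimension, then $\Tor_j^R(Y,F^t_*R)=0$ for all $j>0$ and $t\ge0$.
\end{theorem}

\begin{theorem}[\cite{AB89}] \label{thm-AB}
Every finitely generated module $N$ over a Gorenstein local ring fits in an exact sequence $0\to N\to Y\to Z\to0$ of finitely generated modules, with $Y$ of finite projective dimension and $Z$ maximal Cohen--Macaulay or zero.
\end{theorem}

\subsection{Unit modules}

We recall what we need from \cite{QG23}, using the numbering of the arXiv version. An $F$-finite Noetherian ring $R$ has CL-FFRT if, for each prime $\fp$, the modules $F^e_*\widehat{R_\fp}$ $(e\ge0)$ have altogether only finitely many indecomposable summands up to isomorphism. We regard $\Hom_R(F^s_*R,F^t_*R)$ as the set of additive maps $\phi\colon R\to R$ with $\phi(r^{p^s}u)=r^{p^t}\phi(u)$, so that any two such maps can be composed.

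\begin{setup} \label{setup}
The ring $R$ has CL-FFRT. Using \cite[Prop. 3.15]{QG23}, choose $a\ge0$ and $b>0$ so that, for each $\fp$, the set of indecomposable summands of $F^{a+eb}_*\widehat{R_\fp}$ does not depend on $e\geq 0$. Put
\[
\cD^{(e)}=\End_R(F^{a+eb}_*R),\qquad P_e=\Hom_R(F^a_*R,F^{a+eb}_*R),\qquad P^\vee=\Hom_R(F^{a+b}_*R,F^a_*R),
\]
and $\Phi^{e*}=P_e\otimes_{\Dz}(-)$. We abbreviate $P=P_1$ and $\Phi^*=\Phi^{1*}$. The ring of differential operators of $R$ is $\cD=\bigcup_e\cD^{(e)}$, and $\Dz\langle\Phi\rangle=\bigoplus_eP_e$ is a ring under composition.
\end{setup}

The ring $\Dz$ contains $R$ and is module-finite over its central subring $R^{p^a}$. Directly from the definition of $P_e$ we get, for $r\in R$:
\begin{equation} \label{eq-twist}
\Phi^{e*}\text{ takes multiplication by }r^{p^a}\text{ to multiplication by }r^{p^{a+eb}}.
\end{equation}

A left $\Dz\langle\Phi\rangle$-module $M$ is \emph{unit} if the action map $\Phi^*M\to M$ is bijective. ``Finitely generated unit'' refers to finite generation over $\Dz\langle\Phi\rangle$. For a $\Dz$-submodule $N$ of a unit module $M$ we identify $\Phi^{e*}N$ with $P_e\cdot N\sq M$; then $N$ is a unit submodule exactly when $\Phi^*N=N$. A \emph{root} of $M$ is a finitely generated $\Dz$-submodule $M_0$ with $M_0\sq\Phi^*M_0$ and $M=\bigcup_e\Phi^{e*}M_0$.

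\begin{theorem}[Quinlan-Gallego] \label{thm-QG}
In Setup \ref{setup} the following hold.
\begin{enumerate}[\upshape(i)]
\item The functor $\Phi^{e*}$ is an equivalence from $\Dz$-modules to $\cD^{(e)}$-modules. Composition induces isomorphisms $P^{\otimes e}\cong P_e$ and $P\otimes_{\Dz}P^\vee\cong\cD^{(1)}$.
\item A unit module is finitely generated if and only if it has a root. If $M_0$ is a root of $M$ and $N\sq M$ is a unit submodule, then $N\cap M_0$ is a root of $N$.
\item The class of finitely generated unit modules contains $R$ and is closed under kernels, cokernels, extensions and the localizations $M\to M[1/f]$.
\end{enumerate}
\end{theorem}

For (i) see \cite[Thm. 4.9 and its proof, Prop. 5.2]{QG23}, for (ii) see \cite[Props. 5.7, 5.9]{QG23}, and for (iii) see \cite[Cor. 5.11, Props. 6.1--6.3]{QG23}. By (iii), tensoring with a \v Cech complex and applying $\tau^{\le i}$ both preserve bounded complexes of finitely generated unit modules.

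\subsection{Cartier modules}

Let $q$ be a power of $p$. An additive endomorphism $\kappa$ of an $R$-module is \emph{$q^{-1}$-linear} if $\kappa(r^qw)=r\kappa(w)$.

\begin{theorem}[{\cite[Prop. 2.14, Cor. 4.20]{BB11}}] \label{thm-BB}
Let $R$ be an $F$-finite Noetherian $\F_q$-algebra, $W$ a finitely generated module and $\kappa$ a $q^{-1}$-linear endomorphism of $W$. Then the chain $W\supseteq\kappa(W)\supseteq\kappa^2(W)\supseteq\cdots$ stabilizes, and only finitely many submodules $L\sq W$ satisfy $\kappa(L)=L$.
\end{theorem}

The first assertion is due to Gabber. The second is stated in \cite{BB11} as finiteness of the set of $\kappa$-stable submodules up to nilpotence. This gives the form above, because two submodules on which $\kappa$ is surjective agree up to nilpotence only if they are equal.

\section{Complete intersections} \label{scn-ci}

We start with the rigidity statement, which is valid over any commutative ring. It is a version for torsion complexes of the classical rigidity of Koszul homology. Torsion modules also play a role in the treatment of sequences of length two in \cite[\S5]{GZ25}.

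\begin{lemma} \label{lemma-rigid}
Let $\ul f=f_1,\dots,f_c$ be elements of $R$ and let $X$ be a complex such that each $X[1/f_l]$ is acyclic. Then
\[
H^i(\ul f;X)=0\quad\Longleftrightarrow\quad H^j(\ul f;\tau^{\le i}X)=0\text{ for all }j\ge i.
\]
\end{lemma}
\begin{proof}
The complex $K(\ul f)\otimes\tau^{>i}X$ has no cohomology in degrees $\le i$, so $H^i(\ul f;\tau^{\le i}X)\cong H^i(\ul f;X)$. We may therefore assume that $H^j(X)=0$ for $j>i$. We must show that $H^i(\ul f;X)=0$ forces $H^j(\ul f;X)=0$ for $j>i$.

We induct on $c$, the case $c=0$ being the assumption just made. By \eqref{eq-les}, $f_c$ is injective on $H^i(\ul f';X)$. This module becomes zero after inverting $f_c$, so it is zero. By induction $H^j(\ul f';X)=0$ for all $j\ge i$. Now \eqref{eq-les} gives $H^j(\ul f;X)=0$ for $j>i$.
\end{proof}

\begin{proposition} \label{prop-gap}
Let $R$ be a local complete intersection of any characteristic, and let $C=\check C(\ul x)$ for some sequence $\ul x$ in $R$. If $H^i(C)=0$ then $N=\coker(C^i\to C^{i+1})$ has finite flat dimension.
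\end{proposition}
\begin{proof}
Both the hypothesis and the conclusion can be checked after the faithfully flat extension $R\to\widehat R$. So assume $R=S/(\ul f)$, with $S$ regular local and $\ul f=f_1,\dots,f_c$ a regular sequence. Lift $\ul x$ to $S$ and let $X$ be the \v Cech complex of $S$ on the sequence $\ul x,\ul f$. Then each $X[1/f_l]$ is acyclic and $X\otimes_SR=C$. By (K3), for any complex $Z$ of $S$-modules,
\[
H^j(Z\Lotimes_SR)\cong H^{j+c}(\ul f;Z).
\]
In particular $H^{i+c}(\ul f;X)=0$. Put $X'=\tau^{\le i+c}X$ and $X''=\tau^{>i+c}X$, and consider the exact triangle
\[
X'\Lotimes_SR\longrightarrow C\longrightarrow X''\Lotimes_SR
\]
in the derived category of $R$. By Lemma \ref{lemma-rigid} the first term has cohomology only in degrees $<i$. The third has cohomology only in degrees $>i$. Hence $\tau^{>i}C\simeq X''\Lotimes_SR$.

Since $S$ has finite global dimension, $X''$ is quasi-isomorphic to a bounded complex of flat $S$-modules. Thus $\tau^{>i}C$ has finite flat dimension over $R$. This complex is $N\to C^{i+2}\to C^{i+3}\to\cdots$, and its terms other than $N$ are flat and almost all zero. So $N$ has finite flat dimension.
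\end{proof}

\begin{remark}
In characteristic $p$, Proposition \ref{prop-gap} can also be deduced from the Tor-rigidity of Frobenius over complete intersections, proved for finitely generated modules by Avramov and Miller \cite{AM01} and for arbitrary modules by Funk and Marley \cite{FM19}.
\end{remark}

The module $N$ is not finitely generated. The next two lemmas extract from Proposition \ref{prop-gap} a finite amount of data, which can then be spread out.

\begin{lemma} \label{lemma-factor}
Over a Gorenstein local ring $R$, any map from a finitely generated module $N_0$ to a module $N$ of finite flat dimension factors through a finitely generated module of finite projective dimension.
\end{lemma}
\begin{proof}
Take $0\to N_0\to Y\to Z\to0$ as in Theorem \ref{thm-AB}. If $L$ is flat and $j>0$ then $\Ext^j_R(Z,L)\cong\Ext^j_R(Z,R)\otimes L=0$. Dimension shifting along a finite flat resolution of $N$ gives $\Ext^1_R(Z,N)=0$, so the given map extends to $Y$.
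\end{proof}

\begin{lemma} \label{lemma-uct}
Let $K$ be a complex of free modules, put $N=\coker(K^i\to K^{i+1})$, and let $L$ be a module. There is an exact sequence, natural in $K$,
\[
H^i(K)\otimes L\longrightarrow H^i(K\otimes L)\longrightarrow\Tor_1^R(N,L)\longrightarrow0.
\]
\end{lemma}
\begin{proof}
Let $W=\coker(K^{i-1}\to K^i)$ and let $B$ be the image of $K^i\to K^{i+1}$. Then $H^i(K\otimes L)$ is the kernel of the composite $W\otimes L\to B\otimes L\to K^{i+1}\otimes L$. The first map is surjective, and its kernel is the image of $H^i(K)\otimes L$. The kernel of the second is $\Tor_1^R(N,L)$.
\end{proof}

The last step of the following proof propagates a vanishing map along Frobenius, as is done for regular rings in \cite{Lyu06} and \cite{KZ18}. Theorem \ref{thm-PS} replaces the flatness of Frobenius.

\begin{theorem} \label{thm-ci}
Let $R$ be a Noetherian ring of characteristic $p>0$, let $I\sq R$ be an ideal and let $i$ be an integer. Suppose that $R_\fp$ is a complete intersection and that $H^i_I(R)_\fp=0$. Then $H^i_I(R)[1/h]=0$ for some $h\notin\fp$.
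\end{theorem}
\begin{proof}
Choose generators of $I$, let $K_e$ be as in \eqref{eq-frob}, and put $N_e=\coker(K_e^i\to K_e^{i+1})$ and $N=\varinjlim N_e$. By Proposition \ref{prop-gap}, $N_\fp$ has finite flat dimension over $R_\fp$. By Lemma \ref{lemma-factor}, the map $(N_0)_\fp\to N_\fp$ factors through a finitely generated $R_\fp$-module of finite projective dimension. This module and $(N_0)_\fp$ are finitely presented, so the transition map $(N_0)_\fp\to(N_u)_\fp$ already factors through it for some $u$. Moreover $H^i(K_u)$ is finitely generated and $\varinjlim H^i(K_e)_\fp=0$, so $H^i(K_u)_\fp\to H^i(K_v)_\fp$ is zero for some $v\ge u$.

All of this, including a finite free resolution of the intermediate module, involves finitely many maps between finitely generated modules. After replacing $R$ by $R[1/h]$ for a suitable $h\notin\fp$, we may thus assume:
\begin{enumerate}[(i)]
\item $N_0\to N_u$ factors through a finitely generated module $Y$ of finite projective dimension;
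\item $H^i(K_u)\to H^i(K_v)$ is zero.
\end{enumerate}

Fix $t\ge0$, put $L=F^t_*R$, and let $\xi\in H^i(K_0\otimes L)$. By (i) and Theorem \ref{thm-PS}, the map $\Tor_1^R(N_0,L)\to\Tor_1^R(N_u,L)$ is zero. Lemma \ref{lemma-uct} then shows that the image of $\xi$ in $H^i(K_u\otimes L)$ comes from $H^i(K_u)\otimes L$. By (ii), $\xi$ maps to zero in $H^i(K_v\otimes L)$.

In view of \eqref{eq-frob}, this says that $H^i(K_t)\to H^i(K_{t+v})$ is zero. As $t$ was arbitrary, $H^i_I(R)=\varinjlim H^i(K_t)=0$.
\end{proof}

\begin{corollary} \label{cor-ci}
Let $R$ be a Noetherian ring of characteristic $p>0$. Among the minimal elements $\fq$ of $\Supp H^i_I(R)$, only finitely many are such that $R_\fq$ is a complete intersection. In particular, if all but finitely many local rings of $R$ are complete intersections, then $H^i_I(R)$ has closed support.
\end{corollary}
\begin{proof}
Suppose that the set $\Sigma$ of such $\fq$ is infinite. Some irreducible component $V(\fp)$ of its closure contains infinitely many points of $\Sigma$, so $\fp\subsetneq\fq$ for some $\fq\in\Sigma$. Then $R_\fp$ is a complete intersection, and $H^i_I(R)_\fp=0$ by the minimality of $\fq$. Theorem \ref{thm-ci} gives a neighborhood of $\fp$ that misses $\Sigma$. This is impossible, because $\fp$ lies in the closure of $\Sigma$.
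\end{proof}

\section{Koszul cohomology of unit modules} \label{scn-koszul}

A ring with CL-FFRT need not be Cohen--Macaulay, so Section \ref{scn-ci} does not apply to its quotients. We use instead the exactness of $\Phi^*$, first to treat vanishing in all large degrees. For the top Koszul cohomology of a single $F$-module over a regular ring, compare \cite[Thm. 4.1]{GZ25}.

\begin{lemma} \label{lemma-ghost}
Let $\ul f=f_1,\dots,f_c$ and $n=2^c$. If each of the maps of complexes $Z_0\to Z_1\to\cdots\to Z_n$ is zero on $H^j$ for all $j\ge i$, then $H^j(\ul f;Z_0)\to H^j(\ul f;Z_n)$ is zero for all $j\ge i+c$.
\end{lemma}
\begin{proof}
Induct on $c$, the case $c=0$ being trivial, and let $j\ge i+c$. By induction, both $Z_0\to Z_{n/2}$ and $Z_{n/2}\to Z_n$ are zero on $H^{j-1}(\ul f';-)$ and on $H^j(\ul f';-)$. By \eqref{eq-les}, the first map sends $H^j(\ul f;Z_0)$ into the image of $H^{j-1}(\ul f';Z_{n/2})$, and the second map kills this image.
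\end{proof}

\begin{proposition} \label{prop-top}
In Setup \ref{setup}, let $X$ be a bounded complex of finitely generated unit modules and let $\ul f=f_1,\dots,f_c \in R$. For each $i$, the set of primes $\fp$ such that $H^j(\ul f;X)_\fp=0$ for all $j\ge i$ is open.
\end{proposition}
\begin{proof}
Choose a root $M^j$ of each $X^j$ and, starting from the lowest degree, put $X_0^j=M^j+d(X_0^{j-1})$. The differential $d$ commutes with the action of $P$, so each $X_0^j$ is a root of $X^j$. We obtain an increasing chain of subcomplexes $X_e=\Phi^{e*}X_0$ with union $X$, whose terms are finitely generated over $R$. Let $\ul g_e$ denote the sequence of $p^{a+eb}$-th powers of the $f_l$. The entries of $\ul g_0$ are central in $\Dz$, so $K(\ul g_0)\otimes X_e$ is a complex of $\Dz$-modules.

Let $\fp$ belong to the set in question. By (K1), $H^j(\ul g_0;X)_\fp=0$ for $j\ge i$. Put $n=2^c$. By finite generation we can choose $0=e_0<e_1<\dots<e_n$ and $h\notin\fp$ such that $h$ kills the images of all the maps
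\[
H^j(\ul g_0;X_{e_{k-1}})\longrightarrow H^j(\ul g_0;X_{e_k})\qquad(j\ge i,\ 1\le k\le n).
\]
Then so does $h^{p^a}$. Fix $e\ge0$ and apply the exact functor $\Phi^{e*}$. By \eqref{eq-twist}, $h^{p^{a+eb}}$ kills the images of the maps
\[
H^j(\ul g_e;X_{e+e_{k-1}})\longrightarrow H^j(\ul g_e;X_{e+e_k})\qquad(j\ge i,\ 1\le k\le n).
\]

Now apply Lemma \ref{lemma-ghost} to $Z_k=K(\ul g_e)\otimes X_{e+e_k}[1/h]$. It shows that $K(\ul f)\otimes Z_0\to K(\ul f)\otimes Z_n$ is zero on cohomology in degrees $\ge i+c$. By (K2), $K(\ul f)[-c]$ is a direct summand of $K(\ul f)\otimes K(\ul g_e)$. Hence
\[
H^j(\ul f;X_e)[1/h]\longrightarrow H^j(\ul f;X_{e+e_n})[1/h]
\]
is zero for all $j\ge i$. Since $h$ does not depend on $e$, passing to the limit gives $H^j(\ul f;X)[1/h]=0$ for $j\ge i$.
\end{proof}

\begin{theorem} \label{thm-koszul}
In Setup \ref{setup}, let $X$ be a bounded complex of finitely generated unit modules and let $\ul f$ be any finite sequence in $R$. Then $H^i(\ul f;X)$ has closed support for every $i$.
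\end{theorem}
\begin{proof}
Put $X'=\check C(\ul f)\otimes X$. Each $K(\ul f)[1/f_l]$ is contractible, so the natural map $X'\to X$ induces isomorphisms on $H^\bullet(\ul f;-)$. Each $X'[1/f_l]$ is acyclic, so Lemma \ref{lemma-rigid} over $R_\fp$ gives
\[
H^i(\ul f;X)_\fp=0\quad\Longleftrightarrow\quad H^j(\ul f;\tau^{\le i}X')_\fp=0\text{ for all }j\ge i.
\]
By Theorem \ref{thm-QG}(iii), $\tau^{\le i}X'$ is a bounded complex of finitely generated unit modules. The condition on the right is therefore open by Proposition \ref{prop-top}.
\end{proof}

\begin{corollary} \label{cor-quotient}
In Setup \ref{setup}, let $M$ be a finitely generated unit module, for instance $M=R$, and let $\ul f=f_1,\dots,f_c$ be a regular sequence on $M$. Then $H^i_I(M/\ul fM)$ has closed support for all $I$ and $i$.
\end{corollary}
\begin{proof}
If $\ul x$ generates $I$ then (K3) gives $H^i_I(M/\ul fM)\cong H^{i+c}(\ul f;\check C(\ul x)\otimes M)$, and Theorem \ref{thm-koszul} applies.
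\end{proof}

\begin{remark}
These proofs use only the exactness of $\Phi^*$, property \eqref{eq-twist}, the existence of roots, and stability under kernels and localization at an element. Over any Noetherian regular ring of characteristic $p$, $F$-finite or not, Lyubeznik's $F$-finite $F$-modules have these properties, with $a=0$, $b=1$ and $\Phi^*$ the Frobenius pullback \cite[\S\S1--2]{Lyu97}. So Theorem \ref{thm-koszul} holds for them too. This answers \cite[Question 4.2]{GZ25}, without its hypothesis that $\ul f$ be a regular sequence.
\end{remark}

\section{Finite length} \label{scn-length}

Blickle and B\"ockle prove finite length for $F$-modules over regular $F$-finite rings by passing to Cartier modules \cite{BB11}. We follow the same route. In our situation a root carries several $q^{-1}$-linear operators rather than one, and we merge them by adjoining variables.

\begin{lemma} \label{lemma-several}
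Let $R$ be $F$-finite and Noetherian, let $W$ be a finitely generated module, and let $\kappa_1,\dots,\kappa_r$ be $q^{-1}$-linear endomorphisms of $W$. For a submodule $L$ put $\kappa(L)=\sum_j\kappa_j(L)$. If $\kappa(L)\sq L$ then the chain $\kappa^e(L)$ stabilizes. Only finitely many submodules satisfy $\kappa(L)=L$.
\end{lemma}
\begin{proof}
For any module $L$ write $L'=L\otimes_{\F_p}\F_q[t_1,\dots,t_r]$. Then $R'$ is an $F$-finite Noetherian $\F_q$-algebra. Let $\tau$ be the $q^{-1}$-linear endomorphism of $\F_q[t_1,\dots,t_r]$ that sends $\mu=(t_1\cdots t_r)^{q-1}$ to $1$ and kills the other monomials whose exponents are all $<q$. Define a $q^{-1}$-linear endomorphism of $W'$ by
\[
\kappa'(w\otimes g)=\sum_j\kappa_j(w)\otimes\tau(t_jg).
\]
We claim that $\kappa'(L')=\kappa(L)'$ for every submodule $L\sq W$. The inclusion $\sq$ is clear. For the other, note that $\tau(t_l\mu/t_j)$ is $1$ if $l=j$ and $0$ otherwise. So $\kappa'(w\otimes\mu/t_j)=\kappa_j(w)\otimes1$, and the claim follows because $\kappa'(L')$ is an $R'$-submodule. As $L\mapsto L'$ is injective, both assertions follow from Theorem \ref{thm-BB}.
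\end{proof}

For the rest of the section we work in Setup \ref{setup}. Let $M$ be a unit module. The isomorphism $\Phi^{e*}M\cong M$ makes $M$ a $\cD^{(e)}$-module, with
\[
\delta\cdot(\alpha m)=(\delta\circ\alpha)m\qquad(\delta\in\cD^{(e)},\ \alpha\in P_e,\ m\in M).
\]
These structures are compatible, since $P_{e+1}$ is spanned by $P_e\circ P$. Hence $M$ is a $\cD$-module, and morphisms of unit modules are $\cD$-linear. On $R$ this is the usual structure. The same is then true for localizations, to which a $\cD$-module structure extends uniquely, and for local cohomology, by the \v Cech complex.

By Theorem \ref{thm-QG}(i), $N\mapsto\Phi^{e*}N$ is an isomorphism from the lattice of $\Dz$-submodules of $M$ onto the lattice of $\cD^{(e)}$-submodules, and it is the $e$-th iterate of $N\mapsto\Phi^*N$. Given a $\Dz$-submodule $N$, we may thus define a $\Dz$-submodule $\cC(N)$ by
\[
\Phi^*\cC(N)=\cD^{(1)}N.
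\]

\begin{lemma} \label{lemma-C}
Let $M$ be a unit module and let $N$ denote a $\Dz$-submodule.
\begin{enumerate}[\upshape(i)]
\item We have $\Phi^{e*}\cC^e(N)=\cD^{(e)}N$. Moreover $N\sq\Phi^*N$ if and only if $\cC(N)\sq N$.
\item The operation $\Phi^*$ permutes the $\cD$-submodules of $M$, with inverse $\cC$.
\item There are additive maps $\kappa_1,\dots,\kappa_r\colon M\to M$ such that $\kappa_j(s^{p^{a+b}}m)=s^{p^a}\kappa_j(m)$ for $s\in R$, and $\cC(N)=\sum_j\kappa_j(N)$ for all $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a $\Dz$-submodule $L$, the definition gives $N\sq\Phi^*L\Leftrightarrow\cC(N)\sq L$. Iterating, $N\sq\Phi^{e*}L\Leftrightarrow\cC^e(N)\sq L$. So $\Phi^{e*}\cC^e(N)$ is the smallest $\cD^{(e)}$-submodule containing $N$, and (i) follows.

The $\cD$-submodules are those that lie in the image of $\Phi^{e*}$ for every $e$. Since $\Phi^*$ is injective on submodules, $N$ has this property if and only if $\Phi^*N$ does. In that case $N=\Phi^*\cC(N)$, which gives (ii).

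For (iii), use $M\cong P\otimes_{\Dz}M$ to let $\phi\in P^\vee$ act on $M$ by $\phi\cdot(\alpha m)=(\phi\circ\alpha)m$, where $\alpha\in P$ and $\phi\circ\alpha\in\Dz$. Checking on elements of the form $\alpha m$, we see that for $\lambda\in\Dz$ and $\beta\in P$
\[
\lambda(\phi\cdot m)=(\lambda\circ\phi)\cdot m,\qquad\phi\cdot(\lambda m)=(\phi\circ\lambda)\cdot m,\qquad\beta(\phi\cdot m)=(\beta\circ\phi)\cdot m.
\]
Hence $P^\vee\cdot N$ is a $\Dz$-submodule. Since $P\circ P^\vee$ spans $\cD^{(1)}$, we have $\Phi^*(P^\vee\cdot N)=\cD^{(1)}N$, that is, $\cC(N)=P^\vee\cdot N$. Finally, $P^\vee$ is a finitely generated $R$-module, on which $s \in R$ acts by $\phi\mapsto s^{p^a}\circ\phi=\phi\circ s^{p^{a+b}}$. So it is finitely generated as a right $\Dz$-module, and we let the $\kappa_j$ be the actions of a set of generators.
\end{proof}

The next theorem answers the question in \cite[Rmk. 5.12]{QG23}. For regular rings, finiteness of the set of submodules goes back to Hochster \cite{Hoc07}.

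\begin{theorem} \label{thm-finite-sub}
A finitely generated unit module $M$ has only finitely many unit submodules. In particular, it has finite length in the category of unit modules. Moreover, $M$ has a root $L$ with $\cC(L)=L$.
\end{theorem}
\begin{proof}
Fix a root $M_0$. By Lemma \ref{lemma-C}(i) we have $\cC(M_0)\sq M_0$. So the $\kappa_j$ of Lemma \ref{lemma-C}(iii) restrict to $q^{-1}$-linear endomorphisms of the finitely generated $R$-module $F^a_*M_0$, where $q=p^b$, and Lemma \ref{lemma-several} applies to them.

Let $N\sq M$ be a unit submodule. If $N_0$ is a root of $N$ then $\cC(N_0)\sq N_0\sq\Phi^*\cC(N_0)$, so $\cC(N_0)$ is again a root of $N$. Start with the root $N\cap M_0$ and apply $\cC$ repeatedly. By Lemma \ref{lemma-several} we reach a root $L\sq M_0$ of $N$ with $\cC(L)=L$. The same lemma says that there are only finitely many such $L$, and $L$ determines $N=\bigcup_e\Phi^{e*}L$.
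\end{proof}

We turn to differential operators. The shape of the next statement is that of the regular case \cite[\S5]{Lyu97}, and Step 2 of its proof is the usual argument with test elements.

\begin{proposition} \label{prop-simple}
Let $M\ne0$ be a finitely generated unit module whose only unit submodules are $0$ and $M$. Then $M$ is a finite direct sum of simple $\cD$-modules.
\end{proposition}
\begin{proof}
Let $\fp$ be a maximal element of $\Ass_RM$. The unit submodule $H^0_\fp(M)$ is nonzero, hence equal to $M$, and so $\Ass_RM=\{\fp\}$. Choose a root $M_0$ with $\cC(M_0)=M_0$. The $R_\fp$-module $(M_0)_\fp$ has finite length, say $\ell$.

For a $\cD$-submodule $N$, let $\overline N$ be the set of $m\in M$ such that $sm\in N$ for some $s\notin\fp$. This is a $\cD$-submodule, because each differential operator commutes with some power of $s$. Call $N$ \emph{saturated} if $\overline N=N$; for instance, $0$ is saturated. We have $M/\Phi^*N\cong\Phi^*(M/N)$, and $\Phi^*$ is exact and faithful. By \eqref{eq-twist}, $N$ is therefore saturated if and only if $\Phi^*N$ is. Thus $\Phi^*$ and $\cC$ permute the saturated $\cD$-submodules.

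\emph{Step 1: a chain $N^0\subsetneq\dots\subsetneq N^n$ of saturated $\cD$-submodules has $n\le\ell$.} For large $e$ the modules
\[
N^j\cap\Phi^{e*}M_0=\Phi^{e*}\big(\cC^e(N^j)\cap M_0\big)
\]
are distinct, and hence so are the modules $\cC^e(N^j)\cap M_0$. As the $\cC^e(N^j)$ are saturated, these submodules of $M_0$ remain distinct after localizing at $\fp$. So $n\le\ell$.

\emph{Step 2: if $N$ is a $\cD$-submodule with $\overline N=M$, then $N=M$.} Pick $s\notin\fp$ such that the nonzero $\Dz$-module $L_0=s^{p^a}M_0$ lies in $N$, and put $L_e=\cC^e(L_0)\sq M_0$. By Lemma \ref{lemma-C}(iii),
\[
L_1\supseteq\cC(s^{p^{a+b}}M_0)=s^{p^a}\cC(M_0)=L_0.
\]
So the $L_e$ increase, and they stabilize at some $L\ne0$ with $\cC(L)=L$. Then $L\sq\Phi^*L$, and $\bigcup_e\Phi^{e*}L$ is a nonzero unit submodule, hence equal to $M$. For large $e$ we have $\Phi^{e*}L=\Phi^{e*}\cC^e(L_0)=\cD^{(e)}L_0\sq N$. Thus $N=M$.

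\emph{Step 3: every $\cD$-submodule $N$ is a direct summand.} By Step 1, minimal nonzero saturated $\cD$-submodules exist. They are permuted by $\Phi^*$, so their sum is a unit submodule and equals $M$. Again by Step 1, there is a saturated $\cD$-submodule $N'$ that is maximal subject to $N\cap N'=0$.

Suppose that $\overline{N+N'}\ne M$. Then some minimal nonzero saturated $\cD$-submodule $S$ is not contained in $\overline{N+N'}$, and by minimality $S\cap\overline{N+N'}=0$. It follows that $N\cap(N'+S)=0$. Since $0$ is saturated, also $N\cap\overline{N'+S}=0$, contradicting the choice of $N'$. So $\overline{N+N'}=M$, and Step 2 gives $M=N\oplus N'$.

By Step 3, $M$ is semisimple over $\cD$ and all its $\cD$-submodules are saturated. By Step 1 its length is at most $\ell$.
\end{proof}

\begin{theorem} \label{thm-D-length}
If $R$ has {\upshape CL-FFRT}, every finitely generated unit module has finite length over $\cD$. This applies to $R$, to $R[1/f]$ for $f\in R$, and to $H^{i_1}_{I_1}\circ\cdots\circ H^{i_s}_{I_s}(R)$ for all ideals $I_j$ and integers $i_j$.
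\end{theorem}
\begin{proof}
Theorem \ref{thm-finite-sub} provides a finite filtration by unit submodules whose successive quotients satisfy the hypothesis of Proposition \ref{prop-simple}. The modules listed are finitely generated unit by Theorem \ref{thm-QG}(iii).
\end{proof}

\section{A Gorenstein ring with nonclosed support} \label{scn-example}

Two ideas in this section come from Bhatt and Ma \cite[\S2]{BM26}: using a family of degree zero line bundles with infinitely many torsion members, and removing the contribution of the trivial bundle by a finite quotient. We work on the product of an elliptic curve with $\PP^2$ in place of an abelian surface. This makes the ring Cohen--Macaulay and kills the local cohomology of its canonical module.

\begin{setup} \label{setup-ex}
Let $k$ be an algebraically closed field. Choose an elliptic curve $E$ and an automorphism $\sigma$ of $E$ of prime order $n$, as follows. If $\operatorname{char}k\ne2$, take any $E$, with $\sigma=-1$ and $n=2$. If $\operatorname{char}k=2$, take the curve $y^2+y=x^3$, with $\sigma(x,y)=(\zeta x,y)$ for a primitive cube root of unity $\zeta$, and $n=3$. In both cases $n$ is invertible in $k$, and $G=\langle\sigma\rangle$ acts nontrivially on $H^1(E,\cO_E)$.

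Put $T=E\setminus\{0\}=\Spec B$ and $X=E\times T\times\PP^2$, with $G$ acting on the first factor. For $j\in\Z/n$ let $\Delta_j\sq E\times T$ be the graph of $t\mapsto\sigma^j(t)$. For $m\in\Z^n$ put $|m|=\sum m_j$ and
\[
\cL^m=\cO\Big(\sum_jm_j\Delta_j\Big)\boxtimes\cO_{\PP^2}(|m|).
\]
The group $G$ permutes the $\Delta_j$ cyclically, so it acts on the $B$-algebra $A=\bigoplus_{m\in\N^n}H^0(X,\cL^m)$. Let $J\sq A$ be the sum of the components with all $m_j>0$. Put $R=A^G$ and $I=J\cap R$.
\end{setup}

Let $Y=\PP_X(\cL^{e_1}\oplus\dots\oplus\cL^{e_n})$, where the $e_j$ are the standard basis vectors. Each $\cL^{e_j}$ is ample, so $\cO_Y(1)$ is ample, and $A$, graded by $|m|$, is its section ring. Hence $A$ and $R$ are finitely generated domains of dimension $n+4$.

\begin{lemma} \label{lemma-CM}
The ring $R$ is Cohen--Macaulay.
\end{lemma}
\begin{proof}
Since $R$ is flat over the Dedekind domain $B$, it suffices to treat the fibre over a closed point $t\in T$. On $X_t=E\times\PP^2$, the bundle $\cL^m$ has cohomology only in degree $0$ if $|m|>0$, and only in degree $3$ if $|m|<0$. By base change, $A_t=A\otimes_Bk(t)$ is the section ring of $\cO(1)$ on $Y_t$. It has dimension $n+3$, and $R\otimes_Bk(t)=A_t^G$.

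Write $H^\bullet_+$ for local cohomology at the irrelevant ideal. Then $H^0_+(A_t)=H^1_+(A_t)=0$, and $H^{j+1}_+(A_t)=\bigoplus_{d\in\Z}H^j(Y_t,\cO(d))$ for $j\ge1$. By the cohomology of projective bundles, this sum equals
\[
\bigoplus_{\text{all }m_l\ge0}H^j(X_t,\cL^m)\ \oplus\bigoplus_{\text{all }m_l<0}H^{j-n+1}(X_t,\cL^m).
\]
For $1\le j\le n+1$ the only nonzero term is $H^1(X_t,\cO)=H^1(E,\cO_E)$, which has no nonzero invariants. Hence $H^j_+(A_t^G)=H^j_+(A_t)^G=0$ for $j<n+3$, and $A_t^G$ is Cohen--Macaulay.
\end{proof}

\begin{lemma} \label{lemma-H2}
As a $B$-module, $H^2_I(R)$ is torsion and has infinite support. The canonical module $\omega_R$ of $R$ over $k$ satisfies $H^2_I(\omega_R)=0$.
\end{lemma}
\begin{proof}
Let $U=\Spec A\setminus V(J)$. If all $m_j>0$ and $s\in H^0(X,\cL^m)$, then the nonvanishing locus $X_s$ is affine and $A[1/s]=\bigoplus_{m'\in\Z^n}H^0(X_s,\cL^{m'})$. These loci cover $X$, so $U=\Spec_X\bigoplus_{m\in\Z^n}\cL^m$ is a torus torsor over $X$. Since $J$ is $G$-stable, $IA$ and $J$ have the same radical. Therefore
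\[
H^2_I(R)=H^1(U,\cO_U)^G=\Big(\bigoplus_{m\in\Z^n}W_m\otimes_kH^0(\PP^2,\cO(|m|))\Big)^G,\qquad W_m=H^1\Big(E\times T,\cO\big(\textstyle\sum_jm_j\Delta_j\big)\Big),
\]
where we used that line bundles on $\PP^2$ have no $H^1$.

The $B$-module $W_m$ is finitely generated and commutes with base change, and it vanishes if $|m|>0$. So only the terms with $|m|=0$ contribute. The term $W_0=H^1(E,\cO_E)\otimes_kB$ has no nonzero invariants. As $n$ is prime, $G$ permutes the nonzero $m$ with $|m|=0$ freely. Thus $H^2_I(R)$ is, as a $B$-module, the sum of the $W_m$ over a set of representatives of these orbits.

Let $m\ne0$ and $|m|=0$. A line bundle of degree zero on $E$ has nonzero $H^1$ exactly when it is trivial, so
\[
\Supp_BW_m=T\cap\ker\Big(\sum_jm_j\sigma^j\Big).
\]
In the domain $\End(E)$ the element $\sigma$ is a primitive $n$-th root of unity, and the $m_j$ are not all equal. So the endomorphism $\sum m_j\sigma^j$ is nonzero and has finite kernel. For $m=r(e_1-e_2)$ this kernel contains the $r$-torsion of $E$. This proves the first assertion.

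Since $R$ is a direct summand of $A$, the module $\omega_R$ is a direct summand of $\omega_A=\Hom_R(A,\omega_R)$. On the smooth open set $U$, the module $\omega_A$ is the canonical bundle, which is the pullback of $\omega_X\cong\cO\boxtimes\cO_{\PP^2}(-3)$. Hence
\[
H^2_I(\omega_A)=H^1(U,\omega_U)=\bigoplus_{m\in\Z^n}W_m\otimes_kH^0(\PP^2,\cO(|m|-3)).
\]
The first factor vanishes if $|m|>0$ and the second if $|m|<3$, so the sum is zero.
\end{proof}

\begin{theorem} \label{thm-example}
Let $k$ be an algebraically closed field. There are a finitely generated Gorenstein $k$-domain $R'$ and an ideal $I'\sq R'$ such that the support of $H^2_{I'}(R')$ is not closed. One can take $\dim R'=6$ if $\operatorname{char}k\ne2$, and $\dim R'=7$ if $\operatorname{char}k=2$.
\end{theorem}
\begin{proof}
Take $R$ and $I$ from Setup \ref{setup-ex}, and identify $\omega_R$ with an ideal of $R$. Choose $\theta\in R$ that is not a square in the fraction field. Then $R'=R\oplus\omega_R\sqrt\theta$ is a domain, finite over $R$, and it is Cohen--Macaulay by Lemma \ref{lemma-CM}. Taking the coefficient of $\sqrt\theta$ in a product gives a pairing $R'\times R'\to\omega_R$. It induces an $R'$-linear map $R'\to\Hom_R(R',\omega_R)$, which is bijective because $\End_R(\omega_R)=R$. So $R'$ is Gorenstein.

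Put $I'=IR'$. By Lemma \ref{lemma-H2}, the module $H^2_{I'}(R')=H^2_I(R)\oplus H^2_I(\omega_R)$ is torsion over $B$, with infinite support in $T$. Every prime of its support in $\Spec R'$ therefore lies over a closed point of $T$, and infinitely many closed points occur. So this support has infinitely many minimal elements.
\end{proof}

\end{document}
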